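\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bk}{\mathbf{k}}

\title{Polylogarithmic bounds in the soluble Freiman theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

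\begin{document}

\begin{abstract}
We show that if $A$ is a finite $K$-approximate subgroup of a soluble group, with $K\ge2$, then $A^4$ contains a coset nilprogression of rank and step at most $\log^{O(1)}2K$ and size at least $\exp(-\log^{O(1)}2K)|A|$. The implied constants are absolute. For nilpotent groups this removes the dependence on the step from a theorem of Tointon, and replaces the unbounded powers of $A$ in that theorem by $A^4$. We also show that the polynomial bound remaining in Tointon's theorem is unavoidable if the finite subgroup is to be normalised by $A$. There are applications to linear groups and to growth in residually soluble groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the quantitative structure of approximate groups. A subset $A$ of a group is a \emph{$K$-approximate group} if it is symmetric, contains the identity, and is such that $A^2=\{ab:a,b\in A\}$ is covered by $K$ left translates of $A$. If $A$ is finite then this implies that $|A^n|\le K^{n-1}|A|$. We assume throughout that $K\ge2$, and all implied constants are absolute unless they carry a subscript.

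Theorems of Freiman type compare approximate groups with progressions. Let $x_1,\ldots,x_r$ be elements of a group and let $L_1,\ldots,L_r\in\N$. The \emph{ordered progression} $P_\ord(x;L)$ of \emph{rank} $r$ is the set $\{x_1^{\ell_1}\cdots x_r^{\ell_r}:|\ell_i|\le L_i\}$. We write $P(x;L)$ for the set of values of words containing, for each $i$, at most $L_i$ letters $x_i^{\pm1}$. If the $x_i$ normalise a finite subgroup $H$ and generate an $s$-step nilpotent group modulo $H$, then $HP(x;L)$ is a \emph{coset nilprogression} of rank $r$ and \emph{step} $s$. The associated \emph{nilpotent progression} $\overline P(x;L)$ consists of the products $c_1^{\ell_1}\cdots c_t^{\ell_t}$, where the $c_j$ are the basic commutators of weight at most $s$ in the $x_i$, and $|\ell_j|$ is at most the product of the $L_i$ over the letters of $c_j$, counted with multiplicity. By \cite[Proposition C.1]{nilp} we have $HP_\ord(x;L)\subset HP(x;L)\subset H\overline P(x;L)$.

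In an abelian group these notions coincide, and Sanders proved the following.

\begin{theorem}[Sanders {\cite[Theorem 1.1]{sanders}}]\label{thm:sanders}
If $A$ is a finite $K$-approximate subgroup of an abelian group, then $A^4$ contains a coset progression of rank at most $\log^{O(1)}2K$ and size at least $\exp(-\log^{O(1)}2K)|A|$.
\end{theorem}

The exponents in this theorem and its variants have since been improved \cite{fei,hkl,prs,raghavan}, and polynomial covering bounds are known in abelian groups of bounded exponent \cite{ggmt}. For nilpotent groups, following work of Breuillard and Green \cite{bg} and of Tointon \cite{nilp}, the best bounds that we know of are these.

\begin{theorem}[Tointon {\cite[Theorem 1.6]{polylog}}]\label{thm:tointon}
Let $A$ be a finite $K$-approximate subgroup of an $s$-step nilpotent group. Then there are a subgroup $H\subset A^{K^{e^{O(s)}}}$ normalised by $A$ and an ordered progression $P_\ord(x;L)\subset A^{e^{O(s^2)}\log^{O(s)}2K}$ of rank at most $e^{O(s^2)}\log^{O(s)}2K$ such that $\overline P(x;L)\subset A^{e^{O(s^3)}\log^{O(s^2)}2K}$ and
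\[
|HP_\ord(x;L)|\ge\exp\bigl(-e^{O(s^2)}\log^{O(s)}2K\bigr)|AH|.
\]
\end{theorem}

Much less is known without a bound on the step. In a residually nilpotent group, Tointon covers $A$ by $\exp(K^{O(1)})$ translates of a coset nilprogression of rank $\exp(O(K^{12}))$ inside $A^{O_K(1)}$; see \cite{resid} and \cite[Corollary 5.1]{polylog}. In a soluble group, Tao \cite{tao.solv} obtains a coset nilprogression with bounds that depend on the derived length as well as on $K$. The theorem of Breuillard, Green and Tao \cite{bgt} applies in every group, but gives no explicit bound on the number of translates.

Our main result is that Theorem \ref{thm:sanders} holds in the same form in all soluble groups.

\begin{theorem}\label{thm:main}
Let $A$ be a finite $K$-approximate subgroup of a soluble, or residually soluble, group. Then there is a coset nilprogression $HP(x;L)$ of rank and step at most $\log^{O(1)}2K$ such that
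\[
HP_\ord(x;L)\subset HP(x;L)\subset H\overline P(x;L)\subset A^4,
\]
and such that $A$ is covered by at most $\exp(\log^{O(1)}2K)$ left translates of $HP_\ord(x;L)$. In particular, $|HP_\ord(x;L)|\ge\exp(-\log^{O(1)}2K)|A|$.
\end{theorem}

Here $H$ is normalised by the progression, but not necessarily by $A$. In a nilpotent group it can be enlarged so as to give Theorem \ref{thm:tointon} with the step removed from all bounds but one.

\begin{corollary}\label{cor:normal}
Let $A$ be a finite $K$-approximate subgroup of an $s$-step nilpotent group. Then there are a subgroup $H\subset A^{K^{e^{O(s)}}}$ normalised by $A$ and an ordered progression $P_\ord(x;L)$ of rank at most $\log^{O(1)}2K$ such that $\overline P(x;L)\subset A^4$ and $|HP_\ord(x;L)|\ge\exp(-\log^{O(1)}2K)|AH|$.
\end{corollary}

The possibility of improving the polynomial bound on $H$ in Theorem \ref{thm:tointon} is raised in \cite[Remark 3.11]{polylog}. Theorem \ref{thm:main} improves it to $4$ by giving up normality. The next result shows that if normality is kept then the exponent must be at least of order $K^{1/2}$.

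\begin{prop}\label{prop:example}
For each $k\in\N$ there is a finite $(k+1)^2$-approximate subgroup $A$ of a $2$-step nilpotent group with the following property. If $H\subset A^m$ is a subgroup normalised by $A$, and $P$ is an ordered progression of rank $r$ with $|HP|\ge\delta|AH|$, then $m\ge k-2r-\log_2(1/\delta)$.
\end{prop}

\begin{remark*}
Two natural strengthenings of Theorem \ref{thm:main} are not proved here. The first is to make the number of translates polynomial in $K$. With the rank $O(\log K)$ this would contain the polynomial Bogolyubov conjecture, which is open even in $\mathbb F_2^n$ (see \cite{hkl}). Our exponents are large, and we claim no improvement in abelian groups. The second is to allow an arbitrary ambient group. This would give Corollary \ref{cor:growth} for all groups, and so improve the quantitative form of Gromov's theorem due to Shalom and Tao \cite{st}.
\end{remark*}

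\medskip\noindent\textsc{Applications to other groups.}
In Section \ref{sec:apps} we obtain a Freiman theorem in $GL_n$ of any field, with a rank bound independent of $n$. We also show that a residually soluble group is virtually nilpotent if a single ball of large radius $n$ has size at most $\exp(\log^{1+c}n)$.

\medskip\noindent\textsc{The method.}
We work with \emph{charts}, which are finite sets whose multiplication is described to first order by addition in a normed space of small dimension. A chart contains a large coset nilprogression (Section \ref{sec:charts}). After passing to a large subset of $A^2$, only polylogarithmically many layers of the derived series matter (Section \ref{sec:tools}). We lift a chart through these layers one at a time (Section \ref{sec:ext}). Each lift moves the chart into a higher power of the set, and the main work is to bring it back into a fixed power (Section \ref{sec:vectors}). The essential point is that both operations \emph{add} to the dimension an amount that does not depend on the current dimension.

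Several ingredients are borrowed. The almost-periodicity lemma is due to Croot and Sisask \cite{cs} and Sanders \cite{sanders}. Its combination with Chang's covering argument \cite{chang} and with Bohr sets follows Green and Ruzsa \cite{gr} and Sanders \cite{sanders,revisited}. The normal series is modelled on those of \cite{nfdl,resid}, which rest on a lemma of Gleason, and induction along the derived series is the strategy of \cite{tao.solv}. Charts are discrete versions of the $C^{1,1}$ local groups of \cite{h5}, and we use them as Bourgain \cite{bourgain} uses Bohr sets. The use of shortest elements comes from the Frobenius--Bieberbach argument, as in \cite{bgt}. Cocycles are straightened by averaging, as in \cite{kazhdan}.

\section{Standard tools}\label{sec:tools}

We write $[g,h]=g^{-1}h^{-1}gh$, and let a group act on functions on itself by $(gf)(x)=f(g^{-1}x)$. We use \emph{Ruzsa's covering lemma} in the form that if $X,Y$ are finite and $|XY|\le K|Y|$ then $X\subset X'YY^{-1}$ for some $X'\subset X$ of size at most $K$ \cite[Lemma 5.1]{bgt}. The next lemma is often stated only for abelian groups, so we include the proof.

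\begin{lemma}[Croot--Sisask, Sanders]\label{lem:cs}
Let $A$ be a finite $K$-approximate group and let $k\in\N$. Then there is a symmetric set $S\subset A^2$ containing $1$ such that $S^k\subset A^4$ and $|S|\ge\exp(-O(k^2\log^22K))|A|$.
\end{lemma}
\begin{proof}
Let $f=\E_{a\in A}\,a1_{A^2}$, which equals $1$ on $A$ and vanishes off $A^3$. For an $l$-tuple $\mathbf a$ put $f_{\mathbf a}=\frac1l\sum_ia_i1_{A^2}$. Let $p=2\log2K$. If the $a_i$ are independent and uniform in $A$, Hoeffding's inequality gives $\E\|f_{\mathbf a}-f\|_p^p\le O(p/l)^{p/2}|A^3|$. Hence, for some $l=O(k^2\log 2K)$, at least half of these tuples are \emph{good}, meaning that $\|f_{\mathbf a}-f\|_p\le|A|^{1/p}/4k$.

For $t\in A$ the tuple $t\mathbf a$ has entries in $A^2$. There are therefore a tuple $\mathbf b$ and a set $T\subset A$ of size at least $|A|/2K^l$ such that $t^{-1}\mathbf b$ is good for all $t\in T$, so that $\|f_{\mathbf b}-tf\|_p\le|A|^{1/p}/4k$. Let $S=T^{-1}T$. If $g\in S^k$ then $\|gf-f\|_p\le|A|^{1/p}/2$. Thus $gf$ does not vanish on all of $A$, and $g\in A^4$.
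\end{proof}

\begin{definition*}[tame set]
Let $M\ge2$ be an integer. A finite symmetric set $S$ containing $1$ is \emph{$M$-tame} if, for every $n\in\N$, the set $S^n$ is covered by at most $2^{M+n/1000}$ left translates of $S$.
\end{definition*}

Homomorphic images of an $M$-tame set are $M$-tame, and are $2^{M+1}$-approximate groups.

\begin{corollary}\label{cor:cs}
Let $A$ be a finite $K$-approximate subgroup of a group $G$, and let $\eta>0$.
\begin{enumerate}
\item There is an $O(\log^42K)$-tame set $S$ with $S^{12}\subset A^4$ and $|S|\ge\exp(-O(\log^42K))|A|$.
\item There are a symmetric set $T\subset A^2$ with $|T|\ge\exp(-O_\eta(\log^42K))|A|$ and a unit vector $v\in\ell^2(G)$ supported on $A^5$ such that $\|tv-v\|\le\eta$ for all $t\in T$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $T$ be given by Lemma \ref{lem:cs}, with $k$ a large multiple of $\log2K$. Then $|T^{2n+1}|\le K^{8n/k+8}|A|$, so (i) holds for $S=T^2$ by Ruzsa's covering lemma. For (ii), note that $|T^kA|\le K^4|A|$. Some set $Y=T^jA$ with $0\le j<k$ therefore satisfies $|TY|\le K^{4/k}|Y|$, and we may take $v=|Y|^{-1/2}1_Y$.
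\end{proof}

\begin{lemma}\label{lem:dissoc}
Let $S$ be $M$-tame, let $t_1,\ldots,t_m\in S^{200}$, and put $W_j=\{t_j^{e_j}\cdots t_1^{e_1}:e_i\in\{0,1\}\}$, with $W_0=\{1\}$. If $t_j\notin W_{j-1}S^2W_{j-1}^{-1}$ for every $j$, then $m\le2M$.
\end{lemma}
\begin{proof}
The $2^m$ sets $t_m^{e_m}\cdots t_1^{e_1}S$ are disjoint, as one sees by considering the largest index at which two choices of exponents differ. They lie in $S^{200m+1}$, so $m\le M+(200m+1)/1000$.
\end{proof}

\begin{lemma}\label{lem:series}
Let $S$ be an $M$-tame subset of a soluble group $G$. Then there are $m\le2M$ and normal subgroups $\{1\}=N_0\le D_0\le N_1\le\cdots\le N_m\le D_m=G$ such that $S^{30}\cap D_i\subset S^2N_i$ for $i\le m$, and $N_{i+1}/D_i$ is abelian for $i<m$.
\end{lemma}
\begin{proof}
Given a term $N_i$ of the derived series, let $D_i$ be the largest term with $S^{30}\cap D_i\subset S^2N_i$. If $D_i\ne G$, let $N_{i+1}$ be the next larger term, and choose $t_{i+1}\in(S^{30}\cap N_{i+1})\setminus S^2N_i$. Then $W_i\subset N_i$, so Lemma \ref{lem:dissoc} applies.
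\end{proof}

\section{Charts}\label{sec:charts}

\begin{definition*}[chart]
Let $d\in\N$. A \emph{chart} of \emph{dimension} $d$ in a group $G$ is a finite set $B\subset G$ containing $1$, together with a map $\phi$ from $B$ to a real normed space of dimension at most $d$, with $\phi(1)=0$ and the following property. Write $\|g\|=\|\phi(g)\|$ and $B_\rho=\{g\in B:\|g\|\le\rho\}$. Then for all $g,h\in B_{100}$ we have $g^{-1},gh\in B$, and
\begin{equation}\label{eq:chart}
\|g^{-1}\|\le2\|g\|,\qquad\|\phi(gh)-\phi(g)-\phi(h)\|\le\|g\|\|h\|/100.
\end{equation}
The \emph{size} of the chart is $|B_1|$. For $0<\rho\le1$ we write $\beta_\rho$ for the probability measure on $B$ proportional to $\max(\rho-\|g\|,0)$.
\end{definition*}

Direct sums of normed spaces always carry the maximum norm. For $U\subset B$ we put $U_\rho=U\cap B_\rho$. We call $U$ \emph{closed at scale} $\delta\le1$ if $1\in U$ and $g^{-1},gh\in U$ for all $g,h\in U_{100\delta}$. In that case $(U_{300\rho},\phi/\rho)$ is a chart of size $|U_\rho|$ for each $\rho\le\delta$, and we write $\beta^U_\rho$ for its measure $\beta_1$. The following lemma applies in particular to these charts.

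\begin{lemma}\label{lem:basic}
Let $B$ be a chart of dimension $d$.
\begin{enumerate}
\item If $g=g_1^{e_1}\cdots g_n^{e_n}$ with $e_i=\pm1$, $g_i\in B$ and $t=\sum\|g_i\|\le25$, then $g\in B_{4t}$ and $\phi(g)=\sum e_i\phi(g_i)+O(t^2)$.
\item If $g,h\in B_{10}$ then $\|g^{-1}h\|\le2\|\phi(h)-\phi(g)\|$.
\item If $g,h\in B_4$ then $\|[g,h]\|$ and $\|\phi(h^{-1}gh)-\phi(g)\|$ are at most $\|g\|\|h\|/10$.
\item The set $H=B_0$ is a subgroup normalised by $B_4$, and $B_\rho H=B_\rho$ for $\rho\le100$.
\item If $0<\rho'\le\rho\le10$ then $|B_\rho|\le(5\rho/\rho')^d|B_{\rho'}|$.
\item We have $\beta_\rho\le e^{O(d)}/|B_\rho|$. Left or right translation by $h\in B$ changes $\beta_\rho$ by at most $e^{O(d)}\|h\|/\rho$ in $\ell^1$, and conjugation by $h\in B_1$ changes it by at most $e^{O(d)}\|h\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a word with no inverses and $t\le50$, induction gives $1+\|g\|/100\le\prod(1+\|g_i\|/100)$. All partial products therefore lie in $B_{2t}$, and the errors in \eqref{eq:chart} sum to $O(t^2)$. Since $\|g_i^{-1}\|\le2\|g_i\|$ and $\phi(g_i^{-1})=-\phi(g_i)+O(\|g_i\|^2)$, this proves (i). For (ii), apply \eqref{eq:chart} to $g$ and $g^{-1}h$. For (iii), apply (ii) to $hg$ and $gh$, and use $h^{-1}gh=g[g,h]$. Part (iv) follows from (iii) and \eqref{eq:chart}.

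By volume, a maximal $\rho'/2$-separated subset of $\phi(B_\rho)$ has at most $(5\rho/\rho')^d$ points, so (v) follows from (ii). Finally, the function $\max(\rho-\|g\|,0)$ has sum at least $\rho|B_{\rho/2}|/2$. Translation by $h\in B_\rho$ changes it pointwise by $O(\|h\|)$, and conjugation by $h\in B_1$ by $O(\rho\|h\|)$, in both cases only on $B_{10\rho}$. With (v) this gives (vi), the translation bound being trivial if $\|h\|>\rho$.
\end{proof}

Fix a chart $B$ of dimension $d$, let $H=B_0$, and put $R=e^{Cd}$ for a large absolute constant $C$. Given $y_1,\ldots,y_j\in B$ and $\bn\in\Z^j$, write $\by^\bn=y_1^{n_1}\cdots y_j^{n_j}$ and $|\bn|=\sum|n_i|\|y_i\|$. We call $g\in B$ \emph{reducible} over $y_1,\ldots,y_j$ if there is $\bn$ such that
\[
|\bn|\le R\|g\|,\qquad\Bigl\|\phi(g)-\sum n_i\phi(y_i)\Bigr\|\le\|g\|/8.
\]
Note that elements of $H$ are always reducible.

\begin{lemma}\label{lem:length}
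A sequence in $B$ whose norms are non-decreasing, and in which no term is reducible over its predecessors, has length $O(d^3)$.
\end{lemma}
\begin{proof}
Let $v_1,v_2,\ldots$ be the images of the terms under $\phi$. Call $v_j$ \emph{new} if its distance from the span of the earlier new vectors is at least $\|v_j\|/16$. There are at most $d$ new vectors. In a combination $u=\sum a_iv_i$ of new vectors the last term has norm at most $16\|u\|$, so by induction $\sum|a_i|\|v_i\|\le17^d\|u\|$.

Consider a block consisting of a new vector, of norm $\lambda$, and the vectors that follow it before the next new one. Any other $v_j$ in the block is within $\|v_j\|/16$ of a combination of earlier new vectors. Rounding the coefficients towards zero gives an integer combination with $|\bn|\le2\cdot17^d\|v_j\|$ and error at most $\|v_j\|/16+d\lambda$. Irreducibility thus forces $\|v_j\|\le16d\lambda$.

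Now take $l\le R$ vectors from the block. Their $2^l$ subset sums are $\lambda/8$-separated, since otherwise the last vector at which two close sums differ would be reducible. Hence $2^l\le(1+256dl)^d$, and $l=O(d^2)$. As $R$ is larger than this bound, each block has length $O(d^2)$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $U$ be closed at scale $\delta$, let $y_1,\ldots,y_j\in U$, and let $g\in U$ with $\|g\|\le\delta/R^3$. Suppose that every element of $U$ of norm at most $\|g\|$ is reducible over $y_1,\ldots,y_j$. Then $g=\by^\bn h$ for some $h\in H\cap U$ and some $\bn$ with $|\bn|\le2R\|g\|$.
\end{lemma}
\begin{proof}
Among the expressions $g=\by^\bn h$ with $h\in U$ and $|\bn|\le2R(\|g\|-\|h\|)$, choose one with $\|h\|$ minimal. Suppose that $\|h\|>0$, and let $\bk$ witness the reducibility of $h$. We have $\by^{\bn+\bk}=\by^\bn z$, where
\[
z=\prod_{i=1}^jw_i^{-1}y_i^{k_i}w_i,\qquad w_i=y_{i+1}^{n_{i+1}}\cdots y_j^{n_j}.
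\]
By Lemma \ref{lem:basic}, $z\in U$ and $\phi(z)=\sum k_i\phi(y_i)+O(|\bk|^2+|\bk||\bn|)$. The error is $O(R^2\|g\|\|h\|)$, and so at most $\|h\|/8$. Hence $\|z^{-1}h\|\le\|h\|/2$, and the expression $g=\by^{\bn+\bk}(z^{-1}h)$ contradicts minimality.
\end{proof}

\begin{prop}\label{prop:extract}
There is a coset nilprogression $HP(x;L)$ of rank and step $O(d^3)$ such that $B_\delta\subset HP_\ord(x;L)$ and $H\overline P(x;L)\subset B_1$, where $\delta=R^{-3}$. The second inclusion holds however large a step is used to define $\overline P(x;L)$.
\end{prop}
\begin{proof}
For as long as possible, let $x_i$ be a shortest element of $B_\delta$ that is not reducible over $x_1,\ldots,x_{i-1}$. By Lemma \ref{lem:length} this stops after $r=O(d^3)$ steps. With $L_i=\lfloor2R\delta/\|x_i\|\rfloor$, Lemma \ref{lem:descent} gives the first inclusion.

Each commutator $[x_i^{\pm1},x_k^{\pm1}]$ is shorter than $x_i$, so by Lemma \ref{lem:descent} it lies in $\langle H,x_1,\ldots,x_{i-1}\rangle$. These subgroups therefore form a central series modulo $H$, and the step is at most $r$.

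There are at most $(4r)^k$ formal commutators of weight $k$, and the norm of each is at most the product of the norms of its letters. Thus in any element $\prod c_j^{\ell_j}$ of $\overline P(x;L)$ we have $\sum|\ell_j|\|c_j\|\le\sum_{k\ge1}(8rR\delta)^k\le1/4$, and Lemma \ref{lem:basic} (i) gives the second inclusion.
\end{proof}

\section{Almost invariant vectors}\label{sec:vectors}

The \emph{density} of a finite set $T\subset G$ on a chart $B$ is $\max_{x\in G}\beta_1(x^{-1}T)$. In this section we prove the following.

\begin{prop}\label{prop:key}
There is an absolute constant $\eta>0$ for which the following holds. Let $v$ be a unit vector in a unitary representation $\cH$ of a soluble group $G$, and let $T\subset G$ be a finite set with $\|tv-v\|\le\eta$ for all $t\in T$. Suppose that $T$ has density at least $e^{-m}$ on a chart $B$ of dimension $d$, where $m\ge1$. Then there is a chart $B'$ of dimension $d+O(m)$ and size at least $\exp(-(d+m)^{O(1)})|B_1|$ such that $\|gv-v\|\le1$ for all $g\in B'$.
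\end{prop}

We first make the density of $T$ essentially maximal. If the conclusion then fails, we produce a vector on which a large closed subset of $B$ acts almost by scalars. Maximality forces these scalars to be close to $1$, and this leads to a contradiction.

Solubility is used only in the next lemma, whose proof follows the standard analysis of quasi-primitive linear groups (see \cite{mw}).

\begin{lemma}\label{lem:clifford}
Let $\cH$ be a unitary representation of a group $\Gamma$ with a finite soluble normal subgroup $H$. There is a finite orthogonal decomposition $\cH=\bigoplus_a\cH_a$ whose parts are permuted by $\Gamma$, with stabilisers $\Gamma_a$, and there are $n_a\in\N$, such that the following hold. We write $w_a$ for the component of a vector $w$ in $\cH_a$.
\begin{enumerate}
\item For all $w,u\in\cH$ we have $\E_{h\in H}|\langle hw,u\rangle|^2=\sum_a\E_{h\in H}|\langle hw_a,u\rangle|^2$.
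\item For all $w,u\in\cH$ we have $\E_{h\in H\cap\Gamma_a}|\langle hw_a,u\rangle|^2\le\|w_a\|^2\|u_a\|^2/n_a$.
\item There is a subgroup $\Gamma_a'\le\Gamma_a$ of index at most $\exp(O(\log^42n_a))$ such that $H\cap\Gamma_a'$ acts on $\cH_a$ by scalars. If these scalars are all $1$, then $\cH_a$ is the space $\cH^H$ of $H$-fixed vectors and $\Gamma_a'=\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the algebra of operators spanned by $H$. Consider the orthogonal decompositions that refine $\cH^H\oplus(\cH^H)^\perp$, are permuted by $\Gamma$, and have all their projections in $\mathcal A$. These have at most $|H|$ non-zero parts; choose one with as many as possible. If $\cH^H\ne0$ then it is one of the parts, because $\mathcal A$ acts on it by scalars.

For $a\ne b$, the operator $X:u\mapsto\E_h\langle u,hw_b\rangle hw_a$ commutes with $H$, and hence with the projections. So $\operatorname{tr}(X^*X)=\langle X^*w_a,w_b\rangle=0$, and $X=0$. This proves (i).

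Let $Y\le H\cap\Gamma_a$ be normal in $\Gamma_a$. The $Y$-isotypic components of $\cH_a$ are permuted by $\Gamma_a$ and have their projections in $\mathcal A$. Their translates under $\Gamma$ refine the decomposition, so by maximality $\cH_a$ is $Y$-isotypic. In particular, $\cH_a$ is a multiple of one irreducible representation of $H\cap\Gamma_a$. Let $n_a$ be its degree; then (ii) is Schur orthogonality.

Let $\bar H\le U(n_a)$ be the image of this representation, and $Z$ its group of scalars. By the last paragraph, every abelian characteristic subgroup of $\bar H$ lies in $Z$. Let $F$ be the Fitting subgroup of $\bar H$. If $F$ had step $c\ge3$ then $\gamma_{c-1}(F)$ would be abelian and not central. So $[F,F]\le Z(F)=Z$. Each element of $F\setminus Z$ is thus conjugate to a non-trivial scalar multiple of itself, and has trace zero. Coset representatives of $Z$ in $F$ are therefore orthogonal matrices for the trace inner product, and $|F/Z|\le n_a^2$. The Fitting subgroup $F/Z$ of the soluble group $\bar H/Z$ contains its centraliser. As a group of order $n$ has at most $n^{\log_2n}$ automorphisms, we obtain $\nu:=|\bar H/Z|\le\exp(O(\log^22n_a))$.

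Let $\Gamma_a'$ be the kernel of the conjugation action of $\Gamma_a$ on $\bar H$. This action fixes $Z$, so the index of $\Gamma_a'$ is at most $|\mathrm{Aut}(\bar H/Z)||\mathrm{Hom}(\bar H/Z,Z)|\le\nu^{1+\log_2\nu}$. The image of $H\cap\Gamma_a'$ in $\bar H$ is $Z$. If $Z$ is trivial then so is $\bar H$, by solubility. In that case $\langle\E_hhw,w\rangle>0$ for non-zero $w\in\cH_a$, so $\cH_a$ is not orthogonal to $\cH^H$. Hence $\cH_a=\cH^H$ and $\Gamma'_a=\Gamma$.
\end{proof}

For the rest of the section we work in the setting of Proposition \ref{prop:key}. Put $D=d+m$, $\eps=10^{-8}$ and $\eta=\eps^2/100$. We call a positive number \emph{moderate} if it lies between $\exp(-D^{O(1)})$ and $\exp(D^{O(1)})$. A finitely supported measure $\nu$ on $G$ is identified with the operator $\sum\nu(g)g$.

Let $C_0$ be a large absolute constant. Suppose that some chart has dimension at most two more than that of $B$, has size at least $\exp(-D^{C_0})|B_1|$, and increases the density of $T$ by a factor of more than $1+\eps$. Then we replace $B$ by this chart. That can happen only $O(m)$ times. Keeping the value of $D$, we may therefore assume that $B$ has dimension $d=O(D)$, that $T$ has density $\sigma\ge e^{-D}$ on $B$, and that
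\begin{equation}\label{eq:max}
\parbox{0.8\textwidth}{$T$ has density at most $(1+\eps)\sigma$ on every chart of dimension $d+2$ and size at least $\exp(-D^{C_0})|B_1|$.}
\end{equation}
We only apply \eqref{eq:max} to charts whose size is at least a moderate multiple of $|B_1|$, and the implied constants below do not depend on $C_0$. These applications are therefore valid once $C_0$ is large enough.

Let $U$ be closed at scale $\rho$. We say that a unit vector $w$ has \emph{quality} $q$ on $(U,\rho)$ if, for some $x\in G$, the measure $\mu(g)=\beta^U_\rho(g)1_T(xg)$ satisfies $\|\mu w\|\ge q\sigma$.

\begin{lemma}\label{lem:quality}
Suppose that $|U_\rho|/|B_1|$ is moderate, and that $w$ has quality $q\ge1-100\eps$ on $(U,\rho)$.
\begin{enumerate}
\item If $U'\subset U$ is closed at scale $\rho'\le\rho$, then $w$ has quality $q-e^{O(D)}\rho'/\rho$ on $(U',\rho')$.
\item Let $\Omega=\{g\in U_{8\rho}:\|gw-w\|\le1/100\}$. Then $U_\rho\subset X\Omega$ for some $X\subset U_\rho$ with $|X|\le e^{O(D)}$.
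\item Let $y\in U$ and $N\in\N$ satisfy $4N\|y\|\le\rho$. There is a non-empty set $E\subset\{0,\ldots,N-1\}$ such that $\|y^nw-y^{n'}w\|\le1/50$ for $n,n'\in E$, and such that the subset $\Sigma=\{\omega:|\E_{n\in E}\,\omega^n|\ge1/2\}$ of the unit circle is covered by $e^{O(D)}$ arcs of length $1/N$.
\item In the setting of \textup{(iii)}, there is $\omega$ of modulus $1$ such that $\|\E_{0\le n<N}\,\bar\omega^ny^nw\|\ge e^{-O(D)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{lem:basic} (vi) gives
\begin{equation}\label{eq:average}
\|\beta^U_\rho*\nu-\beta^U_\rho\|_1\le e^{O(d)}\rho'/\rho
\end{equation}
for every probability measure $\nu$ on $U_{\rho'}$. Part (i) follows from the triangle inequality on taking $\nu=\beta^{U'}_{\rho'}$.

Let $u=\mu w/\|\mu w\|$. By \eqref{eq:max} the mass of $\mu$ is at most $(1+\eps)\sigma$, so $\sum\mu(g)\|gw-u\|^2\le202\eps\sigma$. The set $Z=\{g\in U_\rho:\|gw-u\|\le1/200\}$ thus has $\mu(Z)\ge\sigma/2$, and so $|Z|\ge e^{-O(D)}|U_{8\rho}|$. Since $U_\rho Z^{-1}\subset U_{8\rho}$ and $Z^{-1}Z\subset\Omega$, Ruzsa's covering lemma gives (ii).

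For (iii), let $E$ index the powers $y^n$ lying in the most popular set $x\Omega$, so that $|E|\ge e^{-O(D)}N$. The large sieve inequality \cite{montgomery} states that $\sum_k|\sum_{n\in E}\omega_k^n|^2=O(N|E|)$ for $1/N$-separated points $\omega_k$. Hence $\Sigma$ contains only $O(N/|E|)$ such points.

Finally, $\|\E_{n\in E}\,y^nw\|\ge49/50$, so the spectral measure of $y$ at $w$ gives $\Sigma$ mass at least $1/2$. One of the arcs has mass at least $e^{-O(D)}$, and its midpoint satisfies (iv).
\end{proof}

Let $0<\lambda\le1$ be a parameter, on which no implied constant below depends, and put $v'=v-\beta_\lambda v$. If $\|v'\|\le1/4$ then $\|gv-v\|\le1/2+e^{O(d)}\|g\|/\lambda$ for all $g\in B$. The chart $(B_{300\rho},\phi/\rho)$, for a suitable $\rho=e^{-O(d)}\lambda$, then proves Proposition \ref{prop:key}, provided that $\lambda$ is moderate. We therefore assume that
\begin{equation}\label{eq:rough}
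\|v'\|>1/4,
\end{equation}
and aim to deduce that $\lambda\ge\exp(-D^{C_1})$ for an absolute constant $C_1$. We deal first with $H=B_0$.

\begin{lemma}\label{lem:finite}
There are a set $U^0\subset B$ closed at scale $1$, a moderate $\rho_0\le1/8$ with $|U^0_{\rho_0}|/|B_1|$ moderate, a closed $\langle U^0\rangle$-invariant subspace $\cK$, and a unit vector $w_0\in\cK$ of quality $1-10\eps$ on $(U^0,\rho_0)$, such that $H_0=H\cap U^0$ acts on $\cK$ by scalars. If it acts trivially, then $B_1\subset U^0$ and $w_0=(1-\beta_\lambda)v_0$ for some $v_0$ with $\|v_0\|\le8$.
\end{lemma}
\begin{proof}
Let $w=v'/\|v'\|$, and let $\rho=e^{-CD}$ with $C$ large. By \eqref{eq:average} there is $x$ such that $T_1=B_\rho\cap x^{-1}T$ has $\beta_\rho(T_1)\ge(1-\eps)\sigma$. If $b,b'\in T_1$ and $g=b^{-1}b'$, then
\[
\|gv'-v'\|\le2\|gv-v\|+\|g\beta_\lambda g^{-1}-\beta_\lambda\|_1\le4\eta+e^{O(d)}\rho\le5\eta.
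\]
Hence $\|bw-b'w\|\le20\eta$, and $w$ has quality $1-2\eps$ on $(B,\rho)$. By Lemma \ref{lem:quality} (ii) there are orthonormal vectors $u_1,\ldots,u_k$, with $k\le e^{O(D)}$, such that $\sum_i|\langle gw,u_i\rangle|^2\ge0.99$ for all $g\in B_\rho$.

Apply Lemma \ref{lem:clifford} with $\Gamma=\langle B_1\rangle$. Since $B_\rho H=B_\rho$, part (i) gives
\[
0.99\le\sum_a\E_{g\in B_\rho}\sum_i|\langle gw_a,u_i\rangle|^2.
\]
The term indexed by $a$ is at most $\|w_a\|^2$. By part (ii) it is also at most
\[
\frac{\|w_a\|^2}{n_a}\sum_i\E_{g\in B_\rho}\|(u_i)_{ga}\|^2\le\|w_a\|^2\frac{k\,|B_{8\rho}\cap\Gamma_a|}{n_a|B_\rho|}.
\]
Call $a$ \emph{good} if the last fraction is at least $1/100$, except that we discard the part $\cH^H$ if the component of $w$ there has norm less than $1/2$. Then $\sum_{a\text{ good}}\|w_a\|^2\ge1/2$. For good $a$, both $n_a$ and $|B_\rho|/|B_{8\rho}\cap\Gamma_a|$ are at most $e^{O(D)}$.

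Fix $u\in T_1w$. For each $b\in T_1$ we have $\sum_a\|bw_a-u_{ba}\|^2\le400\eta^2$. Averaging over $b$ and using Markov's inequality, we find a good $a$ with $w_a\ne0$ for which
\[
T_2=\{b\in T_1:\|bw_a-u_{ba}\|\le\eps\|w_a\|\}
\]
has $\beta_\rho(T_2)\ge(1-2\eps)\sigma$. Put $U^0=B\cap\Gamma_a'$, $\cK=\cH_a$, $w_0=w_a/\|w_a\|$ and $\rho_0=e^{-CD}\rho$. We have $|U^0_{64\rho}|\ge|B_{8\rho}\cap\Gamma_a|/[\Gamma_a:\Gamma_a']$, so $|U^0_{\rho_0}|/|B_1|$ is moderate.

By \eqref{eq:average} there is $b\in B_\rho$ with $\beta^{U^0}_{\rho_0}(b^{-1}T_2)\ge(1-3\eps)\sigma$. For $g\in U^0\cap b^{-1}T_2$, the vector $gw_0$ is within $\eps$ of the fixed vector $b^{-1}u_{ba}/\|w_a\|$. By \eqref{eq:max}, the rest of $(xb)^{-1}T$ has measure at most $4\eps\sigma$. This gives the stated quality. The last assertion follows from Lemma \ref{lem:clifford} (iii) and \eqref{eq:rough}, since the projection onto $\cH^H$ commutes with $\beta_\lambda$.
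\end{proof}

We now treat the rest of the chart, one short element at a time.

\begin{lemma}\label{lem:scalar}
There are moderate numbers $\rho$ and $\Lambda$, a set $U$ closed at scale $\rho$ with $|U_\rho|/|B_1|$ moderate, and a unit vector $w$, such that
\begin{enumerate}
\item $w$ has quality $1-12\eps$ on $(U,\rho)$;
\item $\|gw-\langle gw,w\rangle w\|\le\Lambda\|g\|$ for all $g\in U_\rho$;
\item if $\delta\le\rho$ and $\|\beta^U_\delta w\|\ge1/2$, then $\lambda\ge\exp(-D^{O(1)})\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J=O(D^3)$ be the bound from Lemma \ref{lem:length}, and let $\kappa=\eps/J$. Put $\rho_j=\rho_0Q^{-j}$, where $Q$ is a large moderate number depending only on $D$. We construct sets $U^0\supset U^1\supset\cdots$, elements $y_j$, scalars $\omega_j$ of modulus $1$ and unit vectors $w_j\in\cK$, such that
\begin{enumerate}[label=(\alph*)]
\item $U^j$ is closed at scale $\rho_j$, contains $H_0$ and $y_1,\ldots,y_j$, and has $|U^j_{\rho_j}|\ge Q^{-O(dj)}|U^0_{\rho_0}|$;
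\item $w_j$ has quality $1-10\eps-j\kappa$ on $(U^j,\rho_j)$;
\item $\|(y_i-\omega_i)gw_j\|\le\|y_i\|/\rho_j$ for all $i\le j$ and $g\in U^j_{\rho_j}$;
\item if $j\ge1$ then $w_j=\sum c_ggw_{j-1}$, with $g$ ranging over $B_{\rho_{j-1}}$ and $\sum|c_g|\le Q$.
\end{enumerate}
We stop at stage $j$ if every element of $U^j_{\rho_{j+1}}$ is reducible over $y_1,\ldots,y_j$. Otherwise we let $y_{j+1}$ be a shortest one that is not. The norms of the $y_j$ are non-decreasing, so we stop with $j\le J$.

Given an expression $z=\by^\bn h$ with $h\in H_0$, write $\omega(z)$ for the product of $\prod\omega_i^{n_i}$ and the scalar by which $h$ acts on $\cK$. By (c) and the triangle inequality,
\begin{equation}\label{eq:word}
\|(z-\omega(z))u\|\le|\bn|/\rho_j\qquad(u\in U^j_{\rho_j}w_j).
\end{equation}

To describe the inductive step, we write $U,\rho,w,y$ for $U^j,\rho_j,w_j,y_{j+1}$. We use scales $\rho>\delta_1>\delta_2>\delta_3>\rho_{j+1}$. The four successive ratios are large moderate numbers, chosen in this order and depending only on $D$, and their product is $Q$. In particular, each application of Lemma \ref{lem:quality} (i) will cost at most $\kappa/3$.

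\smallskip\noindent\emph{Commutators with $y$.}
Let $g\in U_{100\delta_1}$. Since $[y,g]$ is shorter than $y$, Lemma \ref{lem:descent} expresses it as $\by^\bn h$ with $|\bn|\le R\|y\|\|g\|$. Put $\xi(g)=\omega([y,g])$. As $yg=gy[y,g]$ and $\delta_1\le\rho/100R$, we obtain from \eqref{eq:word} that
\begin{equation}\label{eq:commute}
\|ygu-\xi(g)gyu\|\le\|y\|\qquad(u\in U_\rho w).
\end{equation}
Let $N=\lfloor\delta_1/4\|y\|\rfloor$, so that $\|y\|\le1/1000N$. Three applications of \eqref{eq:commute} give
\begin{equation}\label{eq:mult}
|\xi(gg')-\xi(g)\xi(g')|\le3/1000N\qquad(g,g'\in U_{10\delta_1}).
\end{equation}
Apply Lemma \ref{lem:quality} (ii) and (iii) on $(U,\delta_1)$. Let $g\in\Omega$, and let $n\ge0$ be a difference of two elements of $E$. Both $y^ngw$ and $gy^nw$ are within $3/100$ of $w$, while \eqref{eq:commute} gives $\|y^ngw-\xi(g)^ngy^nw\|\le1/1000$. Thus $|\xi(g)^n-1|\le1/10$, and so $\xi(g)\in\Sigma$. By \eqref{eq:mult}, it follows that $\xi(U_{\delta_1})$ is covered by $k\le e^{O(D)}$ arcs of length $1/N$. Note that $N\ge100k$, since $\|y\|\le\rho_{j+1}$.

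\smallskip\noindent\emph{The next closed set.}
We claim that no $g\in U_{800\delta_2}$ has $1/N\le|\arg\xi(g)|\le4/N$. Indeed, the powers $g,\ldots,g^{3k}$ lie in $U_{\delta_1}$. By \eqref{eq:mult}, their images under $\xi$ would advance around the circle in steps between $0.9/N$ and $5/N$, without completing a circuit. Each of the $k$ arcs would contain at most two of them, which is absurd.

It follows from the claim and \eqref{eq:mult} that
\[
U^{j+1}=U'=\{g\in U_{800\delta_2}:|\arg\xi(g)|\le1/N\}
\]
is closed at scale $\delta_2$. Taking quotients of elements of $U_{\delta_2/8}$ whose images lie in a common arc, we see likewise that $|U'_{\delta_2}|\ge|U_{\delta_2/8}|/k$. If $g$ is $y$, or some $y_i$, or an element of $H_0$, then $\|ygw-gyw\|\le2\|y\|/\rho$ by (c). So $|\xi(g)-1|\le3\|y\|/\rho\le1/2N$, and $g\in U'$. This proves (a). We also have, by \eqref{eq:commute},
\begin{equation}\label{eq:central}
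\|ygu-gyu\|\le2/N\le16\|y\|/\delta_1\qquad(g\in U',\ u\in U_\rho w).
\end{equation}

\smallskip\noindent\emph{The next vector.}
Let $\mu$ witness the quality of $w$ on $(U',\delta_3)$. Consider the positive operator $\Phi=\sigma^{-2}\mu^*\mu$, and put $r=\langle\Phi w,w\rangle\ge1/2$. For $p\in\N$, the operator $\Phi^p$ is a measure on $U'_{8p\delta_3}$ of mass at most $2^p$, by \eqref{eq:max}. For any vector $u$ the sequence $\langle\Phi^nu,u\rangle$ is log-convex. Hence, if $\Phi^pu\ne0$, the unit vector $\tilde u=\Phi^pu/\|\Phi^pu\|$ satisfies
\begin{equation}\label{eq:logconvex}
\langle\Phi\tilde u,\tilde u\rangle\ge\bigl(\|\Phi^pu\|/\|u\|\bigr)^{1/p}\ge\langle\Phi u,u\rangle/\|u\|^2.
\end{equation}
In particular $\|\Phi^pw\|\ge r^p$, and $\tilde w$ has at least the quality of $w$ on $(U',\delta_3)$.

Let $N'=\lfloor\delta_3/4\|y\|\rfloor$. Lemma \ref{lem:quality} (iv), applied to $\tilde w$, gives $\omega_{j+1}$ such that the operator $F=\E_{0\le n<N'}\,\bar\omega_{j+1}^ny^n$ satisfies $\|F\Phi^pw\|\ge\tau r^p$. Here $\tau=e^{-O(D)}$ does not depend on $p$ or $\delta_3$. Choose $p=D^{O(1)}$ with $(\tau/2)^{1/p}\ge1-\kappa/3$. Then choose $\delta_3$ so small that $800p\delta_3\le\delta_2$ and, using \eqref{eq:central},
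\[
\|F\Phi^pw-\Phi^pFw\|\le2^{p+2}\delta_3/\delta_1\le\tau2^{-p-1}.
\]
We then have $\|\Phi^pFw\|\ge\tau r^p/2$, and we set $w_{j+1}=\Phi^pFw/\|\Phi^pFw\|$. Since $\|Fw\|\le1$, the first inequality of \eqref{eq:logconvex} gives $\langle\Phi w_{j+1},w_{j+1}\rangle\ge(1-\kappa/3)r$. With Lemma \ref{lem:quality} (i), this proves (b).

For $g'\in U'_{\rho_{j+1}}$, the vector $g'w_{j+1}$ is a combination of vectors $gFw$ with $g\in U'_{\delta_2}$, whose coefficients have absolute sum at most $2\cdot4^p/\tau$. Once $Q$ is large, this gives (d), and (c) for $i\le j$. It also gives (c) for $i=j+1$, because by \eqref{eq:central} we have
\[
\|(y-\omega_{j+1})gFw\|\le16\|y\|/\delta_1+2/N'\le32\|y\|/\delta_3.
\]
This completes the construction.

\smallskip\noindent\emph{Conclusion.}
Suppose that we stop at stage $j$, and now put $U=U^j$, $w=w_j$, $\rho=\rho_{j+1}$ and $\Lambda=2R/\rho_j$. Then (i) follows from (b). By Lemma \ref{lem:descent} and \eqref{eq:word}, each $g\in U_\rho$ has an expression $\by^\bn h$ with $|\bn|\le2R\|g\|$ and $\|(g-\omega(g))w\|\le\Lambda\|g\|$. This implies (ii).

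Finally, suppose that $\beta=\beta^U_\delta$ satisfies $\|\beta w\|\ge1/2$. Let $z$ be some $y_i$ or an element of $H_0$. The vector $\beta zw$ is within $\|z\|/\rho_j$ of $\omega(z)\beta w$, and within $e^{O(d)}\|z\|/\delta$ of $\beta w$. So $|\omega(z)-1|\le\Lambda'\|z\|$, where $\Lambda'=e^{O(d)}/\delta$. Thus $H_0$ acts trivially on $\cK$, and $|\omega(\by^\bn h)-1|\le\Lambda'|\bn|$ for all $\bn$ and $h$. In particular $B_1\subset U^0$, and at each step of the construction we had $|\xi(g)-1|\le R\Lambda'\|y\|\|g\|$.

Let $\lambda_1$ be a small moderate multiple of $\delta$. For $g\in B_{\lambda_1}$ the last bound is at most $\|y\|$, so by induction $B_{\lambda_1}$ lies in every $U^i$. Moreover $\|gw-w\|\le(\Lambda+2R\Lambda')\|g\|\le1/2$ on $B_{\lambda_1}$, so $\|\beta_{\lambda_1}w\|\ge1/2$. On the other hand, by (d) and Lemma \ref{lem:finite}, $w$ is a combination of vectors $g(1-\beta_\lambda)v_0$ with $g\in B_1$, whose coefficients have absolute sum at most $Q^J$. Since $gB_\lambda g^{-1}\subset B_{2\lambda}$, the operator $\beta_{\lambda_1}g(1-\beta_\lambda)$ has norm at most $e^{O(d)}\lambda/\lambda_1$. Hence $1/2\le8Q^Je^{O(d)}\lambda/\lambda_1$, which proves (iii).
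\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Take $U,\rho,\Lambda,w$ from Lemma \ref{lem:scalar}, and put $\psi(g)=\langle gw,w\rangle$. For $g,h\in U_{\rho/2}$ we have
\[
|\psi(gh)-\psi(g)\psi(h)|=\bigl|\langle(h-\psi(h))w,(g^{-1}-\psi(g^{-1}))w\rangle\bigr|\le2\Lambda^2\|g\|\|h\|.
\]
Let $\delta=e^{-CD}\rho$ with $C$ large, and let $\delta'=\min(e^{-CD}\delta,10^{-4}/\Lambda)$. The last inequality shows that $B''=U_{300\delta'}$, with the map
\[
g\mapsto\bigl(\phi(g)/\delta',\,1000(\psi(g)-1)\bigr),
\]
is a chart of dimension $d+2$. If $g,h\in U_{\delta'/8}$ and $|\psi(g)-\psi(h)|\le10^{-4}$, then $\|gw-hw\|\le10^{-3}$, and so $g^{-1}h\in B''_1$. The size of $B''$ is therefore at least a constant multiple of $|U_{\delta'/8}|$. Write $\beta''$ for its measure $\beta_1$, and note that $\|gw-w\|\le1/20$ for $g\in B''_1$.

Let $x$ witness that $w$ has quality $1-13\eps$ on $(U,\delta)$. By \eqref{eq:max}, the function $f(g)=\beta''((xg)^{-1}T)$ takes values in $[0,(1+\eps)\sigma]$. By \eqref{eq:average},
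\[
\Bigl\|\sum_g\beta^U_\delta(g)f(g)gw\Bigr\|\ge(1-14\eps)\sigma-\tfrac1{20}(1+\eps)\sigma\ge0.9\sigma.
\]
But $f$ is everywhere within $(1+\eps)\sigma/2$ of the constant $(1+\eps)\sigma/2$, so the left-hand side is at most $\frac12(1+\eps)\sigma(\|\beta^U_\delta w\|+1)$. Hence $\|\beta^U_\delta w\|\ge1/2$, and Lemma \ref{lem:scalar} (iii) gives $\lambda\ge\exp(-D^{C_1})$ for an absolute constant $C_1$. Thus \eqref{eq:rough} fails for $\lambda=\frac12\exp(-D^{C_1})$, and we have seen that this proves the proposition.
\end{proof}

\section{Abelian extensions}\label{sec:ext}

In this section we lift a chart through an abelian normal subgroup.

\begin{prop}\label{prop:ext}
Let $S$ be an $M$-tame subset of a group $G$, let $N\lhd G$ be abelian, and let $\pi:G\to G/N$ be the quotient map. Let $\bar B\subset\pi(S^{12})$ be a chart of dimension $d$. Then there is a chart $B$ in $G$ of dimension $d+O(M^2)$ and size at least $\exp(-(dM)^{O(1)})|\bar B_1||S^2\cap N|$ that is covered by $\exp(M^{O(1)})$ left translates of $S$.
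\end{prop}

We write $N$ additively, and write $b\cdot z$ for the conjugation action of $b\in G/N$ on $z\in N$. We begin by linearising this action. Put $n_0=2M+1$.

\begin{lemma}\label{lem:linear}
In the setting of Proposition \ref{prop:ext}, there are $\delta\ge e^{-O(M)}$, a normed space $W$ of dimension at most $2M$, a subgroup $\tilde N\le N\times W$, and linear maps $\alpha(b):W\to W$ of norm at most $n_0$ for $b\in\bar B_\delta$, with the following properties.
\begin{enumerate}
\item Let $Y$ be the set of $z$ such that $(z,w)\in\tilde N$ for some $w$ with $\|w\|\le1000n_0^2$. For $z\in Y$ this $w$ is unique; call it $\psi(z)$. We have $S^{36}\cap N\subset Y$, and $\|\psi\|\le1$ on $S^{36}\cap N$.
\item If $(z,w)\in\tilde N$ then $(b\cdot z,\alpha(b)w)\in\tilde N$. Moreover $\alpha(1)=1$, and $\alpha(bb')=\alpha(b)\alpha(b')$ whenever $b,b',bb'\in\bar B_\delta$.
\item The set $Y$ is covered by $\exp(M^{O(1)})$ translates of $S^{60}\cap N$.
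\end{enumerate}
\end{lemma}
\begin{proof}
For $j\ge0$ let $X_j$ be the union of the sets $b\cdot(S^{36}\cap N)$ over $b\in\bar B_{20^{-j}}$. These are symmetric subsets of $S^{60}\cap N$ that decrease with $j$ and contain $S^2\cap N$. We have $X_{j-1}\subset n_0X_j$ for some $1\le j\le n_0$. Otherwise, elements of $X_{j-1}\setminus n_0X_j$, listed in order of decreasing $j$, would contradict Lemma \ref{lem:dissoc}. Put $X=X_j$ and $\delta=20^{-j}$, so that $b\cdot X\subset n_0X$ for all $b\in\bar B_\delta$.

Take a maximal sequence $t_1,\ldots,t_m\in2X$ satisfying the hypothesis of Lemma \ref{lem:dissoc}. Then $m\le2M$, and by maximality
\begin{equation}\label{eq:chang}
2X\subset\Bigl\{\sum e_it_i:e_i\in\{-1,0,1\}\Bigr\}+X.
\end{equation}
Iterating this shows that
\begin{equation}\label{eq:poly}
nX\text{ is covered by }(2n)^{2M}\text{ translates of }X\qquad(n\in\N).
\end{equation}

Let $V_0$ be the space of functions $f:X\to\R$ such that $\sum f(x_i)=0$ whenever $x_i\in X$ are at most $10n_0$ elements with sum $0$. Such an $f$ extends additively to $2X$. If it vanishes at each $t_i$, then by \eqref{eq:chang} for each $x\in X$ there is $x'\in X$ with $2f(x)=f(x')$, and so $f=0$. Thus $\dim V_0\le2M$.

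Call $f:X\to\R$ \emph{integral} if $e^{if}$ extends to a character $\chi_f$ of $\langle X\rangle$. Let $I_\theta$ be the set of integral $f$ with $\|f\|_\infty\le\theta$, which lies in $V_0$ if $\theta\le1/10n_0$. By the pigeonhole principle there is $\theta$ with $M^{-O(M)}\le\theta\le1/1000n_0^2$ for which $I_\theta$ and $I_{n_0\theta}$ span the same space $V\le V_0$. Give $V$ the supremum norm, let $W$ be its dual, and set
\[
\tilde N=\{(z,w)\in\langle X\rangle\times W:\chi_f(z)=e^{iw(f)}\text{ for all integral }f\in V\}.
\]
If $(0,w)\in\tilde N$ and $\|w\|\le2/\theta$, then $w$ vanishes on $I_\theta$, and so $w=0$. For $x\in X$, the evaluation functional $w_x$ has norm at most $1$, and $(x,w_x)\in\tilde N$. This proves (i).

For $f\in V$ and $b\in\bar B_\delta$, define $f^b(x)=\sum f(x_i)$, where $b\cdot x=x_1+\cdots+x_{n_0}$ with $x_i\in X$. This is well defined and linear in $f$, and $\|f^b\|_\infty\le n_0\|f\|_\infty$. If $f$ is integral then so is $f^b$, with character $z\mapsto\chi_f(b\cdot z)$. So $f\mapsto f^b$ sends $I_\theta$ into $I_{n_0\theta}$, and hence preserves $V$. Its transpose $\alpha(b)$ satisfies the first assertion of (ii). By the uniqueness in (i), both $\alpha(bb')w_x$ and $\alpha(b)\alpha(b')w_x$ equal $\psi(bb'\cdot x)$. The $w_x$ span $W$, so (ii) follows.

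By \eqref{eq:poly} there is $l\le M^{O(M)}$ with $|(l+1)X|\le(1+\theta/10)|lX|$. Let $\mu$ be the uniform measure on $lX$. If a character $\chi$ of $\langle X\rangle$ has $|\hat\mu(\chi)|\ge1/2$, then $|\chi(x)-1|\le2\theta/5$ for all $x\in X$. So $\chi=\chi_f$ for some $f\in I_\theta$, and $\operatorname{Re}\chi(z)\ge\cos1>1/2$ for all $z\in Y$. For such $z$, Fourier inversion and Parseval's identity give
\[
\mu^{*2n}(z)\ge\frac12\mu^{*2n}(0)-\frac32\int_{|\hat\mu|<1/2}|\hat\mu|^{2n}\ge\frac1{2|nlX|}-\frac{6\cdot4^{-n}}{|X|}.
\]
By \eqref{eq:poly} this is positive for some $n=M^{O(1)}$. Hence $Y\subset2nlX$, and \eqref{eq:poly} gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Let $\bar\phi$ be the map of the chart $\bar B$, and apply Lemma \ref{lem:linear}. The set $B'=\bar B_\delta$, with the map
\[
\phi'(b)=\bigl(1000\bar\phi(b)/\delta,\,200(\alpha(b)-1)\bigr),
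\]
is a chart of dimension $d'=d+4M^2$. If $b,b'\in\bar B_{\delta/8000}$ and $\|\alpha(b)-\alpha(b')\|\le1/200n_0$, then $b^{-1}b'\in B'_1$. By the pigeonhole principle, $|B'_1|\ge\exp(-(dM)^{O(1)})|\bar B_1|$. From now on, norms of elements of $G/N$ refer to $B'$, so that $\|\alpha(x)-1\|\le\|x\|/200$.

Choose a section $s:B'\to S^{12}$ of $\pi$ with $s(1)=1$. For $x,y\in B'_{100}$ put $c_0(x,y)=s(x)s(y)s(xy)^{-1}\in S^{36}\cap N$ and $c=\psi\circ c_0$, so that $\|c\|\le1$. Associativity and Lemma \ref{lem:linear} give the cocycle identity
\begin{equation}\label{eq:cocycle}
c(x,y)+c(xy,u)=\alpha(x)c(y,u)+c(x,yu)
\end{equation}
wherever its terms are defined. For a $W$-valued function $a$ write $\partial a(x,y)=a(xy)-a(x)-\alpha(x)a(y)$, which also satisfies \eqref{eq:cocycle}. Let $u$ be distributed according to the measure $\beta_1$ of $B'$, and put
\[
a_1(x)=\E_u\,c(x,u),\qquad c_1=c+\partial a_1,\qquad a_2(x)=\E_u\,\alpha(u)^{-1}c_1(u,x),\qquad c_2=c_1+\partial a_2.
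\]
Averaging \eqref{eq:cocycle} for $c$ over its last variable, and for $c_1$ over its first, gives
\begin{align*}
c_1(x,y)&=\E_u\bigl(c(x,yu)-c(x,u)\bigr),\\
c_2(x,y)&=\alpha(x)\,\E_u\bigl(\alpha(ux)^{-1}c_1(ux,y)-\alpha(u)^{-1}c_1(u,y)\bigr).
\end{align*}
Lemma \ref{lem:basic} (vi) now shows that $\|c_1(x,y)\|\le\min(2,e^{O(d')}\|y\|)$ for $x,y\in B'_{10}$, and then that $\|c_2(x,y)\|\le e^{O(d')}\|x\|\|y\|$ for $x,y\in B'_1$. The function $a=a_1+a_2$ satisfies $\|a\|\le5$ and $a(1)=0$.

Let $\Lambda=e^{Cd'}$ with $C$ large, and let $B=\{zs(x):z\in Y,\ x\in B'_1\}$. For $g=zs(x)\in B$ define
\[
\zeta(g)=\psi(z)+a(x),\qquad\phi(g)=(\Lambda\phi'(x),\zeta(g)).
\]
Suppose that $g=zs(x)$ and $g'=z's(x')$ lie in $B_{100}$, so that $\psi(z)$ and $\psi(z')$ have norm at most $105$. We have
\[
gg'=\bigl(z+x\cdot z'+c_0(x,x')\bigr)s(xx'),\qquad g^{-1}=\bigl(-x^{-1}\cdot(z+c_0(x,x^{-1}))\bigr)s(x^{-1}).
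\]
By Lemma \ref{lem:linear} both lie in $B$, and
\[
\zeta(gg')=\zeta(g)+\alpha(x)\zeta(g')+c_2(x,x').
\]
The same identity holds with $g^{-1}$ in place of $g'$. As $\|x\|\le\|g\|/\Lambda$ and $\|x'\|\le\|g'\|/\Lambda$, the inequalities \eqref{eq:chart} follow. Thus $B$ is a chart of dimension $d'+2M$.

The set $B_6$ contains $zs(x)$ whenever $z\in S^2\cap N$ and $x\in B'_{1/\Lambda}$, so the bound on the size follows from Lemma \ref{lem:basic} (v). Finally, $B\subset YS^{12}$ is covered by $\exp(M^{O(1)})$ left translates of $S^{72}$, and hence of $S$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\begin{prop}\label{prop:chart}
Let $S$ be an $M$-tame subset of a soluble group $G$. Then $S^{12}$ contains a chart of dimension at most $M^{O(1)}$ and size at least $\exp(-M^{O(1)})|S|$.
\end{prop}
\begin{proof}
Take the series given by Lemma \ref{lem:series}. Starting from the trivial chart in $G/D_m$, we construct charts in the image of $S^{10}$ in each $G/D_i$, and in the image of $S^{12}$ in each $G/N_i$. By the \emph{relative size} of a chart we mean its size divided by the cardinality of the image of $S$. In each of the two steps below we pass to the relevant quotient and continue to write $S$ for the image of $S$.

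\smallskip\noindent\emph{From $G/D_i$ to $G/N_i$.}
Assume that $N_i=\{1\}$, and let $\bar B$ be the chart in $G/D_i$. The set $F=S^2\cap D_i$ equals $S^{30}\cap D_i$, so it is a subgroup normalised by $S$. Let $B=\{g\in S^{10}F:gD_i\in\bar B\}\subset S^{12}$, with the map pulled back from $\bar B$. If $g,h\in B$ and $k\in S^{10}$ satisfy $ghD_i=kD_i$, then $k^{-1}gh\in S^{30}F\cap D_i=F$. Since $S^{10}F$ is also symmetric, $B$ is a chart of the same dimension as $\bar B$. We have $|B_1|\ge|F||\bar B_1|$ and $|S|\le|F||SD_i/D_i|$, so the relative size does not decrease.

\smallskip\noindent\emph{From $G/N_{i+1}$ to $G/D_i$.}
Assume that $D_i=\{1\}$, so that $N=N_{i+1}$ is abelian, and let the chart in $G/N$ have dimension $d$. Let $B$ be given by Proposition \ref{prop:ext}. Since $|S|\le|S^2\cap N||SN/N|$, the relative size falls by a factor of at most $\exp((dM)^{O(1)})$.

Apply Corollary \ref{cor:cs} (ii) to $S$, with $\eta$ as in Proposition \ref{prop:key}, to obtain $T$ and $v$. We have $\sum_x\beta_1(x^{-1}T)=|T|$, and the number of non-zero terms is at most
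\[
|TB^{-1}|=|BT|\le\exp(M^{O(1)})|S^3|\le\exp(M^{O(1)})|T|.
\]
So $T$ has density at least $\exp(-M^{O(1)})$ on $B$, \emph{independently of $d$}. Proposition \ref{prop:key} now gives a chart $B'$ of dimension $d+M^{O(1)}$, at the cost of a further factor $\exp((dM)^{O(1)})$ in size. For $g\in B'$ we have $\|gv-v\|\le1$, so the supports of $gv$ and $v$ meet. Hence $B'\subset S^{10}$.

\smallskip
The second step occurs at most $2M$ times. The dimension is therefore at most $M^{O(1)}$ throughout, and the final relative size is at least $\exp(-M^{O(1)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a homomorphism $\pi$ to a soluble group whose kernel meets $A^{12}$ trivially. By Corollary \ref{cor:cs} (i) and Proposition \ref{prop:chart}, the set $\pi(A^4)$ contains a chart of dimension $d\le\log^{O(1)}2K$ and size at least $\exp(-\log^{O(1)}2K)|A|$. By the choice of $\pi$, its preimage $B$ in $A^4$ is a chart of the same dimension and size.

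Proposition \ref{prop:extract} gives a coset nilprogression of the required rank and step with $B_\delta\subset HP_\ord(x;L)$ and $H\overline P(x;L)\subset A^4$, where $\delta\ge e^{-O(d)}$. By Lemma \ref{lem:basic} (v),
\[
|AB_{\delta/8}^{-1}|\le K^4|A|\le\exp(\log^{O(1)}2K)|B_{\delta/8}|.
\]
Ruzsa's covering lemma therefore covers $A$ by $\exp(\log^{O(1)}2K)$ left translates of $B_{\delta/8}^{-1}B_{\delta/8}\subset B_\delta$.
\end{proof}

\section{Normal subgroups}\label{sec:normal}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
Let $H'P(x;L)$ be the coset nilprogression just constructed. By the last sentence of Proposition \ref{prop:extract}, the step-$s$ nilpotent progression $\overline P(x;L)$ lies in $A^4$. By \cite[Proposition 7.3]{nilp}, with the bounds recorded in \cite[Proposition 3.9]{polylog}, a subgroup contained in $A^m$ lies in a normal subgroup of $\langle A\rangle$ contained in $A^{K^{e^{O(s)}m}}$. Let $H$ be such a subgroup for $H'\subset A^4$. Then $AH$ is covered by $\exp(\log^{O(1)}2K)$ left translates of $HP_\ord(x;L)$.
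\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $G$ be the direct product of $k$ dihedral groups of order $8$. Let the $i$th factor be generated by involutions $a_i$ and $b_i$, and put $z_i=[a_i,b_i]$. Let $V=\langle b_1,\ldots,b_k\rangle\cong\mathbb F_2^k$ and $A=V\cup\{a_1,\ldots,a_k\}$. Since $Va_i\subset\{a_i,a_iz_i\}V$, the set $A^2$ is covered by $1+2k+k^2$ left cosets of $V$.

Let $H$ and $P$ be as in the statement. As $G$ has exponent $4$, we have $|P|\le4^r$, and so $[V:V\cap H]\le|AH|/|H|\le4^r/\delta$. Thus $V\cap H$ has dimension at least $k-2r-\log_2(1/\delta)$. For at least this many indices $i$, some $v\in V\cap H$ involves $b_i$, and then $z_i=[a_i,v]\in H$. The product of these $z_i$ lies in $H$, and any word in $A$ representing it contains each of the corresponding letters $a_i$.
\end{proof}

\section{Applications to linear groups and growth}\label{sec:apps}

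Our first application extends and improves the rank bound $e^{O(n^2)}\log^{O(n)}2K$ and the containment in $A^{K^{O_n(1)}}$ obtained in \cite[\S5]{polylog} for prime fields and fields of characteristic zero.

\begin{corollary}\label{cor:linear}
Let $\Bbbk$ be a field, and let $A\subset GL_n(\Bbbk)$ be a finite $K$-approximate group. Then $A$ is covered by $K^{O_n(1)}\exp(\log^{O(1)}2K)$ left translates of a coset nilprogression $P\subset A^{O_n(1)}$ of rank at most $\log^{O(1)}2K$ and step at most $n-1$.
\end{corollary}
\begin{proof}
Eberhard, Murphy, Pyber and Szab\'o \cite[Theorem 1.2]{emps} provide subgroups $H\lhd\Gamma$ such that $A$ is covered by $K^{O_n(1)}$ cosets of $\Gamma$, the quotient $\Gamma/H$ is nilpotent of step at most $n-1$, and $H\subset A^{O_n(1)}$. Then $A$ is covered by as many left translates of $A^2\cap\Gamma$, which is a $K^3$-approximate group \cite[Lemmas 2.1 and 2.2]{polylog}. Apply Theorem \ref{thm:main} to its image in $\Gamma/H$, and pull back.
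\end{proof}

The second application should be compared with \cite{resid}, where the group is residually nilpotent and the ball is assumed to have size at most $n^{c\log\log n}$.

\begin{corollary}\label{cor:growth}
There are absolute constants $c>0$ and $n_1$ such that the following holds. Let $G$ be a residually soluble group with a finite symmetric generating set $S$ containing $1$. If $|S^n|\le\exp(\log^{1+c}n)|S|$ for some $n\ge n_1$, then $G$ is virtually nilpotent.
\end{corollary}
\begin{proof}
By the pigeonhole principle there is $k\ge\sqrt n$ with $|S^{5k}|\le K|S^k|$, where $K=\exp(O(\log^cn))$. By Ruzsa's covering lemma, $S^{2k}$ is a $K$-approximate group. If $c$ is small and $n$ is large, Theorem \ref{thm:main} covers it by fewer than $k$ left cosets of a finite-by-nilpotent subgroup $\Gamma$. Hence $S^{j+1}\Gamma=S^j\Gamma$ for some $j<2k$, and so $S^j\Gamma=G$. Thus $\Gamma$ has finite index. Being finitely generated and finite-by-nilpotent, it is virtually nilpotent.
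\end{proof}

\begin{thebibliography}{99}
\bibitem{bourgain} J. Bourgain, On triples in arithmetic progression, \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem{bg} E. Breuillard and B. Green, Approximate groups. I. The torsion-free nilpotent case, \emph{J. Inst. Math. Jussieu} 10 (2011).
\bibitem{bgt} E. Breuillard, B. Green and T. Tao, The structure of approximate groups, \emph{Publ. Math. IHES} 116 (2012).
\bibitem{nfdl} E. Breuillard, B. Green and T. Tao, A nilpotent Freiman dimension lemma, \emph{European J. Combin.} 34 (2013).
\bibitem{chang} M.-C. Chang, A polynomial bound in Freiman's theorem, \emph{Duke Math. J.} 113 (2002).
\bibitem{cs} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{emps} S. Eberhard, B. Murphy, L. Pyber and E. Szab\'o, Growth in linear groups, arXiv:2107.06674.
\bibitem{fei} Y. Fei, Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma, arXiv:2611.38354.
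\bibitem{ggmt} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, \emph{Ann. Fac. Sci. Toulouse Math.} 35 (2026).
\bibitem{gr} B. Green and I. Z. Ruzsa, Freiman's theorem in an arbitrary abelian group, \emph{J. Lond. Math. Soc.} 75 (2007).
\bibitem{hkl} K. Hosseini, Z. Kelley and S. Lovett, Improvements and barriers on the Bogolyubov--Ruzsa theorem, arXiv:2612.03344.
\bibitem{kazhdan} D. Kazhdan, On $\varepsilon$-representations, \emph{Israel J. Math.} 43 (1982).
\bibitem{mw} O. Manz and T. R. Wolf, \emph{Representations of solvable groups}, Cambridge University Press, 1993.
\bibitem{montgomery} H. L. Montgomery, The analytic principle of the large sieve, \emph{Bull. Amer. Math. Soc.} 84 (1978).
\bibitem{prs} J. Polcyn, C. Reiher and T. Schoen, The last Schoen theorem, arXiv:2612.02101.
\bibitem{raghavan} R. Raghavan, Improved bounds for the Freiman--Ruzsa theorem, arXiv:2512.11217.
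\bibitem{sanders} T. Sanders, On the Bogolyubov--Ruzsa lemma, \emph{Anal. PDE} 5 (2012).
\bibitem{revisited} T. Sanders, The structure theory of set addition revisited, \emph{Bull. Amer. Math. Soc.} 50 (2013).
\bibitem{st} Y. Shalom and T. Tao, A finitary version of Gromov's polynomial growth theorem, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{tao.solv} T. Tao, Freiman's theorem for solvable groups, \emph{Contrib. Discrete Math.} 5 (2010).
\bibitem{h5} T. Tao, \emph{Hilbert's fifth problem and related topics}, American Mathematical Society, 2014.
\bibitem{nilp} M. C. H. Tointon, Freiman's theorem in an arbitrary nilpotent group, \emph{Proc. Lond. Math. Soc.} 109 (2014).
\bibitem{resid} M. C. H. Tointon, Approximate subgroups of residually nilpotent groups, arXiv:1509.03876.
\bibitem{polylog} M. C. H. Tointon, Polylogarithmic bounds in the nilpotent Freiman theorem, arXiv:1812.06735.
\end{thebibliography}

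\end{document}
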